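\documentclass[12pt]{article}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newcommand\Z{\mathbb Z}
\newcommand\N{\mathbb N}
\newcommand\PP{\mathbb P}
\newcommand\EE{\mathbb E}
\newcommand\G{\mathcal G}
\newcommand\La{\Lambda}
\newcommand\eps{\varepsilon}
\newcommand\one{\mathbf 1}
\newcommand\tmix{t_{\mathrm{mix}}}
\newcommand\Var{\operatorname{Var}}
\newcommand\dist{\operatorname{dist}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{Freezing of $q$-weighted monotone surfaces:\\ cutoff and Gibbs measures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

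\maketitle

\tableofcontents

\begin{abstract}
A monotone surface is the boundary of an order ideal in $\Z^d$. We give it the weight $q^{\text{volume}}$, with $q\ne1$ fixed, and consider the Markov chain that adds or removes one cube at a time. In a box of size $L$ this chain was known to mix rapidly if $d\le3$ or if the bias is large (Greenberg, Pascoe and Randall, 2009; Caputo, Martinelli and Toninelli, 2011). Cutoff was known for $d=2$ (Labb\'e and Lacoin, 2019).

We prove that for every $d\ge2$ and every $q\ne1$ the mixing time is of order $L$ and cutoff holds. We also find all Gibbs measures for $q^{\text{volume}}$ lozenge tilings of the plane: the extreme ones are in bijection with the tilings that have no removable cube. In high dimension the analogous classification fails, and so does rapid mixing in regions other than boxes.

The proofs rest on a uniform freezing estimate. It resembles the one by which Gorin and Olshanski found the $q$-boundary of the extended Gelfand--Tsetlin graph.
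\end{abstract}

\section{Introduction}

\subsection{Origin of the problem}

Stack unit cubes in the corner of a $d$-dimensional box whose longest side is $L$, and give a stack of $n$ cubes the weight $q^n$. For $d=2$ the stacks are Young diagrams. For $d=3$ they are boxed plane partitions, that is, lozenge tilings of a hexagon. This measure is stationary for a Markov chain in which every cube tries to appear or disappear at rate one. By symmetry we may assume $q<1$. The problem is to find how the chain approaches equilibrium as $L\to\infty$ with $q$ fixed. (The case $q=1$ is of a different nature; see Aggarwal--Toninelli \cite{AT}.)

For $d=2$ the chain is the asymmetric exclusion process on a segment. Benjamini, Berger, Hoffman and Mossel \cite{BBHM} showed that it mixes in time of order $L$. Labb\'e and Lacoin \cite{LL} proved cutoff, and Bufetov and Nejjar \cite{BN} found its profile. For general $d$, Greenberg, Pascoe and Randall \cite{GPR} proved rapid mixing when the bias is large. The later version \cite{GRS} requires $1/q>d$ and leaves smaller biases open. Caputo, Martinelli and Toninelli \cite{CMT} treated all $q<1$ for $d=3$, and obtained the order $L$ up to logarithmic factors. To our knowledge, rapid mixing for all $q<1$ has been open for $d\ge4$, and cutoff has been open for every $d\ge3$.

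There is a static counterpart of the problem: to describe all Gibbs measures in infinite volume. For $d=2$ the nontrivial extreme ones are the blocking measures (Liggett \cite{Lig}). For $d=3$ and $q=1$ the translation invariant ones were classified by Sheffield \cite{She}. For $d=3$ and $q<1$ there are many examples, such as skew plane partitions \cite{OR}, the topological vertex \cite{ORV} and the ensembles of Petrov \cite{Pet}. The classification theorems we know of concern Gelfand--Tsetlin patterns, which live in a half-plane (Gorin \cite{Gor}, Cuenca--Gorin \cite{CG}, Gorin--Olshanski \cite{GO}, Olshanski \cite{Ols}).

Our classification parallels the way Gorin and Olshanski \cite[Section 3]{GO} find the boundary of their extended graph. By comparing the weights of nearby configurations, they show that an outer particle of level $N$ is copied to level $N-1$ except with probability exponentially small in $N$, \emph{whatever the other particles do}. The outer particles therefore freeze, and the frozen configuration labels the boundary point.

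In terms of cubes, moving such a particle drags along a row of about $N$ cubes, which can be taken away at a gain in weight. Our freezing estimate is a similar comparison of weights. It needs no product formula for the transition probabilities, and it works in every dimension (Lemma \ref{lem-freeze}). Applied globally, it identifies the Gibbs measures. Applied in cells of bounded size, where uniformity in the boundary condition is essential, it controls the dynamics. The double $q$-lattice of \cite{GO} is not needed.

Several tools are borrowed. Exponential weights on cubes come from \cite{GPR}, and the censoring inequality is due to Peres and Winkler \cite{PW}. Martingale variance bounds for monotone growth models are standard; see Chatterjee \cite{Cha}. Uniqueness through cuts of bounded cost goes back to Bricmont, Lebowitz and Pfister \cite{BLP}, and the essentially one-dimensional nature of the fluctuations for $d=3$ is already exploited in \cite{CMT}.

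\subsection{Main results}

The paper contains three results.

\medskip

1. \textit{Linear mixing time and cutoff in every dimension.} For all $d\ge2$ and $q<1$, the mixing time in a box is of order $L$, and the distance to equilibrium drops from near $1$ to near $0$ within time $O(\sqrt L\log L)$ (Theorem \ref{thm-cutoff}). We do not determine the limit of $\tmix/L$, nor do we prove that it exists.

\medskip

2. \textit{The classification of Gibbs measures for $d=3$.} Each tiling of the plane with no removable cube gives rise to exactly one extreme Gibbs measure, and there are no other extreme measures. A sequence of finite-volume measures converges if and only if its minimal configurations stabilize (Theorems \ref{thm-class} and \ref{thm-martin}, Corollary \ref{cor-tilings}).

\medskip

3. \textit{A phase transition in high dimension.} For large $d$ and a suitable $q$, one frozen surface carries several Gibbs measures, and there are regions in which mixing is exponentially slow (Theorem \ref{thm-ising}). Thus neither the restriction to boxes in item 1 nor the restriction on $d$ in item 2 can simply be dropped.

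\subsection{Organization of the paper}

Section \ref{sect2} introduces the measures and proves the freezing estimate. Section \ref{sect3} treats Gibbs measures. Section \ref{sect4} treats the dynamics and does not depend on Section \ref{sect3}. In Section \ref{sect5} we embed the Ising model into the model of monotone surfaces.

\section{Order ideals and the freezing estimate}\label{sect2}

\subsection{Ideals, regions and Gibbs measures}

We fix $d\ge2$ and $q\in(0,1)$. Constants depend only on $d$ and $q$ unless we say otherwise. Points of $\Z^d$ are called \textit{cubes} and are ordered coordinatewise. We write $\N=\{0,1,\dots\}$, denote the basis vectors by $e_i$, and set
$$
|x|=x_1+\dots+x_d,\qquad \|x\|=\max_i|x_i|,\qquad \one=(1,\dots,1),\qquad Q_y=y+\N^d .
$$

An \textit{ideal} of a partially ordered set is a subset closed under going down. A \textit{pile at $y$} is a finite ideal of $Q_y$. A set $\La\subset\Z^d$ is \textit{convex} if $x\le y\le z$ and $x,z\in\La$ imply $y\in\La$. A finite convex set is a \textit{region}. On the ideals of a region $\La$ we define the probability measure
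$$
\pi_\La(I)=\mathrm{const}\cdot q^{\#I}.
$$

The ideals of $\Z^d$, including $\varnothing$ and $\Z^d$, form a compact subset of $\{0,1\}^{\Z^d}$. Let $V$ be a finite set and $B$ an ideal. Among the ideals that agree with $B$ outside $V$ there is a least one, $B^-$, and a greatest one, $B^+$. We denote by $M_{V,B}$ the law of $B^-\cup I$, where $I$ has law $\pi_{B^+\setminus B^-}$. It depends on $B$ only through the neighbors of $V$, as far as the cubes of $V$ are concerned.

\begin{definition}
A probability measure on the ideals of $\Z^d$ is \textit{Gibbs} if, for every finite $V$, the conditional law of the random ideal $I$ given $I\setminus V$ is $M_{V,I}$.
\end{definition}

A weak limit of Gibbs measures is Gibbs. So is a weak limit of measures $M_{V_n,B_n}$ with $V_n\uparrow\Z^d$.

\subsection{The freezing estimate}

Let $p_d(n)$ be the number of piles at $0$ with $n$ cubes. Bhatia, Prasad and Arora \cite{BPA} proved that $\log p_d(n)=O(n^{(d-1)/d})$. Hence the constants
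$$
a=\tfrac12\log(1/q),\qquad C_0=\sum_{n\ge0}p_d(n)\,q^{n/2}
$$
are finite, and
\begin{equation}\label{eq-tail}
\sum_{n\ge k}p_d(n)\,q^n\le C_0e^{-ak},\qquad k\ge0 .
\end{equation}
An event is \textit{decreasing} if it is preserved by passing to a smaller ideal.

\begin{lemma}\label{lem-freeze}
Assume that either $I$ has law $\pi_\La$ and $y\in\La$, or $I$ has a Gibbs law and $I\cap Q_y$ is almost surely finite. Then for $k\ge0$, for $x\ge y$, and for every decreasing event $E$,
\begin{gather}
\PP\bigl(\#(I\cap Q_y)\ge k\bigr)\le C_0e^{-ak},\label{eq-F1}\\
\PP(x\in I)\le C_0e^{-a(|x-y|+1)},\label{eq-F2}\\
\PP\bigl(E\cap\{y\notin I\}\bigr)\ge \PP(E)/C_0.\label{eq-F3}
\end{gather}
\end{lemma}

\begin{proof}
The set $I\cap Q_y$ is a pile at $y$; in the first case this uses the convexity of $\La$. Fix a nonempty pile $U$ at $y$ and condition on $I\setminus U$. If putting in all of $U$ gives an ideal whose intersection with $Q_y$ is $U$, then leaving $U$ empty also gives an ideal. The second ideal avoids $y$, its conditional probability is $q^{-\#U}$ times that of the first, and it lies in $E$ if the first does. Therefore
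$$
\PP\bigl(E\cap\{I\cap Q_y=U\}\bigr)\le q^{\#U}\,\PP\bigl(E\cap\{y\notin I\}\bigr).
$$
This holds for $U=\varnothing$ as well. Summing over $U$ and using \eqref{eq-tail}, we get \eqref{eq-F1} and \eqref{eq-F3}. If $x\in I$, then $I\cap Q_y$ contains a lattice path from $y$ to $x$, so \eqref{eq-F2} follows from \eqref{eq-F1}.
\end{proof}

\section{The Gibbs measures}\label{sect3}

\subsection{Frozen ideals}

\begin{definition}
An ideal of $\Z^d$ is \textit{frozen} if it has no maximal cube. The \textit{core} of an ideal $I$ is
$$
I^\circ=\{x:\ I\cap Q_x\text{ is infinite}\}.
$$
For a frozen $J$, we denote by $\G(J)$ the set of Gibbs measures under which $I^\circ=J$ almost surely.
\end{definition}

Since $Q_x=\{x\}\cup\bigcup_iQ_{x+e_i}$, the core is a frozen ideal. It is not affected by changing finitely many cubes of $I$. The frozen ideals form a closed set, and $J^\circ=J$ for each of them.

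An infinite ideal of $Q_x$ contains a coordinate ray from $x$. So every frozen ideal has the form
\begin{equation}\label{eq-cyl}
J=J_1\cup\dots\cup J_d,
\end{equation}
where $J_i$ is an ideal invariant under translation by $e_i$. Conversely, all such unions are frozen. For $d=3$ a frozen ideal is thus the union of three cylinders, each built over an arbitrary ideal of $\Z^2$.

\subsection{Formulation of results}

In the next three statements $d=3$.

\begin{theorem}\label{thm-class}
For every frozen $J$ the set $\G(J)$ consists of a single measure $M_J$. The map $J\mapsto M_J$ is a homeomorphism from the set of frozen ideals onto the set of extreme Gibbs measures. Every Gibbs measure is uniquely of the form $\int M_J\,\sigma(dJ)$, and $\sigma$ is the law of the core.
\end{theorem}

\begin{theorem}\label{thm-martin}
Let $V_n\uparrow\Z^3$ be finite sets and let $B_n$ be arbitrary ideals. The measures $M_{V_n,B_n}$ converge weakly if and only if the minimal ideals $B_n^-$ converge. If $B_n^-\to J$, then $J$ is frozen and the limit is $M_J$.
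\end{theorem}

Projection along $\one$ identifies lozenge tilings of the plane with ideals other than $\varnothing$ and $\Z^3$, taken modulo translation by $\one$. Two tilings that differ in finitely many lozenges have lifts that differ in finitely many cubes. So the difference of their volumes is defined, and with it the Gibbs property for the weight $q^{\text{volume}}$.

\begin{corollary}\label{cor-tilings}
The extreme Gibbs measures on lozenge tilings of the plane are the images of the measures $M_J$ with $J\ne\varnothing,\Z^3$. They are in bijection with the tilings that have no removable cube.
\end{corollary}

\subsection{Three lemmas}

The first lemma holds for every $d$.

\begin{lemma}\label{lem-limit}
Let $M_n$ be either $M_{V_n,B_n}$ with $V_n\uparrow\Z^d$ and $J_n=B_n^-$, or an element of $\G(J_n)$. If $J_n\to J$, then $J$ is frozen and every limit point of $\{M_n\}$ lies in $\G(J)$. In particular, $\G(J)$ is nonempty for every frozen $J$.
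\end{lemma}

\begin{proof}
The ideal $B_n^-$ has no maximal cube in $V_n$, so $J$ is frozen. A limit point $M$ is Gibbs, and $I\supset J$ almost surely under $M$. If $y\notin J$, then $y\notin J_n$ for large $n$, and \eqref{eq-F1} holds for $M_n$. (It is trivial when $y\notin B_n^+$.) The event in \eqref{eq-F1} depends on finitely many cubes, so the bound passes to $M$. Thus $I\cap Q_y$ is almost surely finite, and $I^\circ=J$.

For the last claim take $B_n=J$. Every cube of $J$ lies below a cube of $J\setminus V_n$, so $B_n^-=J$.
\end{proof}

From now until the end of the section $d=3$. A \textit{corner} of $J$ is a minimal cube of $\Z^3\setminus J$.

\begin{lemma}\label{lem-corners}
A frozen ideal has at most $12R+5$ corners $y$ with $\|y\|\le R$.
\end{lemma}

\begin{proof}
Let $y$ be a corner. In the notation of \eqref{eq-cyl}, choose for each $i$ an index $\varphi(i)$ with $y-e_i\in J_{\varphi(i)}$. Since $y\notin J_i$, we have $\varphi(i)\ne i$.

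Suppose $\varphi(i)=\varphi(j)=k$ with $i\ne j$. Then $(y_i,y_j)$ is a minimal point of the complement of the planar ideal underlying $J_k$. Such points are pairwise incomparable, so $y_i-y_j$ determines $(y_i,y_j)$. Corners are also pairwise incomparable, so $(y_i,y_j)$ determines $y$. This gives at most $4R+1$ corners for each $k$.

Otherwise $\varphi$ is one of the two $3$-cycles, and we show that each occurs for at most one corner. Let $y$ and $y'$ both have $(\varphi(1),\varphi(2),\varphi(3))=(2,3,1)$. If $y_3\le y_3'$, then $y_1'\le y_1$, because otherwise $y'-e_1\in J_2$ would give $y\in J_2$. In the same way $y_1'\le y_1$ implies $y_2\le y_2'$, and this implies $y_3'\le y_3$. Exchanging the roles of $y$ and $y'$, we conclude that $y=y'$.
\end{proof}

Let $S_R=\{x:\|x\|=R\}$.

\begin{lemma}\label{lem-cut}
For every frozen $J$ there are $c>0$ and an infinite set of integers $R$ such that
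$$
M\bigl(I\cap S_R=J\cap S_R\bigr)\ge c\qquad\text{for all }M\in\G(J).
$$
\end{lemma}

\begin{proof}
Put $f(R)=\sum_y\exp\bigl(-\frac a4\bigl|\|y\|-R\bigr|\bigr)$, the sum being over the corners. By Lemma \ref{lem-corners}, $\sum_{n<R\le2n}f(R)=O(n)$. So there is a constant $K$ with $f(R)\le K$ for infinitely many $R$. Fix such an $R$.

Lemma \ref{lem-freeze} applies to $M$ at every $y\notin J$. If a cube $x\notin J$ lies above no corner, then infinitely many cubes outside $J$ lie below it, and \eqref{eq-F2} gives $M(x\in I)=0$. It remains to control the cubes above corners.

Call a corner \textit{near} if $\bigl|\|y\|-R\bigr|\le r$, and \textit{far} otherwise. Let $E$ be the decreasing event that $I$ contains no cube of $S_R$ lying above a far corner. By \eqref{eq-F2},
$$
1-M(E)\le\sum_{y\text{ far}}\ \sum_{x\in S_R\cap Q_y}C_0e^{-a|x-y|}
\le C\sum_{y\text{ far}}e^{-\frac a2|\|y\|-R|}\le CKe^{-ar/4}.
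$$
Choose $r$ so that the last quantity is at most $1/2$. There are at most $n_0=Ke^{ar/4}$ near corners. Applying \eqref{eq-F3} to them one after another, we see that with probability at least $C_0^{-n_0}/2$ the event $E$ occurs and $I$ contains no near corner. On this event $I\cap S_R=J\cap S_R$ almost surely.
\end{proof}

\subsection{Proofs of Theorems \ref{thm-class} and \ref{thm-martin} and of Corollary \ref{cor-tilings}}

\begin{proof}[Proof of Theorem \ref{thm-class}]
\emph{Step} 1. Let $V_R=\{x:\|x\|<R\}$. Pass to a subsequence of the integers in Lemma \ref{lem-cut} along which $M_{V_R,J}$ converges to a measure $M_J$. By Lemma \ref{lem-limit}, $M_J\in\G(J)$.

Let $M\in\G(J)$, and let $F$ be an event depending on finitely many cubes. The Gibbs property and Lemma \ref{lem-cut} give $M(F)\ge c\,M_{V_R,J}(F)$ for large $R$ in the subsequence. Hence $M\ge cM_J$, and we may assume $c<1$. The measure $(M-cM_J)/(1-c)$ again lies in $\G(J)$. Iterating, we get $M\ge(1-(1-c)^n)M_J$ for all $n$, so $M=M_J$.

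\emph{Step} 2. The map $J\mapsto M_J$ is injective, and it is continuous by Lemma \ref{lem-limit} and Step 1. Its domain is compact, so it is a homeomorphism onto its image.

The core is measurable with respect to the tail $\sigma$-algebra. Therefore the conditional laws of a Gibbs measure given the core are almost surely Gibbs (Georgii \cite[Chapter 7]{Geo}), and by Step 1 they are the measures $M_J$. This gives the integral representation. In any such representation $\sigma$ must be the law of the core. The description of the extreme points follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-martin}]
If a subsequence of $B_n^-$ converges to $J$, then the corresponding measures converge to $M_J$, by Lemma \ref{lem-limit} and Theorem \ref{thm-class}. The claim follows from compactness and the injectivity of $J\mapsto M_J$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-tilings}]
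Take a Gibbs measure on tilings. We first show that the core of a lift $I$ is almost surely nonempty. Let $z$ be the top cube of $I$ on the line $\Z\one$, and put $y=z-k\one$. Fix a pile $U$ at $0$ and consider the event $I\cap Q_y=y+U$, which does not depend on the lift.

On this event, removing $y+U$ changes the tiling in a bounded part of the plane determined by $U$, and lowers the volume by $\#U$. The operation is injective, because afterwards $y$ is the lowest vacant cube of $\Z\one$. So the event has probability at most $q^{\#U}$. It is empty unless $\#U\ge k$. By \eqref{eq-tail}, the core is empty with probability at most $C_0e^{-ak}$, and $k$ is arbitrary.

Now choose the lift for which the top cube of the core on $\Z\one$ is $0$. This choice is not affected by finite changes, so the lifted measure is a Gibbs measure on ideals. Conversely, a Gibbs measure on ideals normalized in this way projects to a Gibbs measure on tilings. It remains to apply Theorem \ref{thm-class}.
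\end{proof}

\section{Mixing time and cutoff}\label{sect4}

\subsection{Formulation of the result}

Here $d\ge2$ is arbitrary again. Let $\La$ be a region. Attach to every cube an independent Poisson clock of rate $1$. When the clock at $x$ rings, we try to add $x$ with probability $q/(1+q)$ and try to remove $x$ otherwise. The attempt is carried out if the result is an ideal of $\La$. This chain is irreducible and reversible with respect to $\pi_\La$. Let $\Delta(t)$ be the total variation distance to $\pi_\La$ at time $t$, maximized over the initial state, and let
$$
\tmix(\eps)=\inf\{t:\Delta(t)\le\eps\}.
$$

\begin{theorem}\label{thm-cutoff}
Let $d\ge2$, $q\in(0,1)$ and $\eps\in(0,\frac12)$. There are constants $C=C(d,q)$ and $C_\eps=C_\eps(d,q)$ such that for every box $\La=\prod_{i=1}^d\{0,\dots,L_i-1\}$ with $L=\max_iL_i$ large enough,
\begin{gather*}
L/2\le\tmix(1-\eps)\le\tmix(\eps)\le CL,\\
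\tmix(\eps)-\tmix(1-\eps)\le C_\eps\sqrt L\,\log L .
\end{gather*}
\end{theorem}

The case $q>1$ follows by taking complements and reflecting the box.

For the rest of the section $\La$ is such a box, and $X_t$ is the chain started from the full box, unless another initial state is indicated. The proof has two parts. The freezing estimate shows that a small pile disappears quickly. A translation argument shows that the time at which the pile becomes small is concentrated.

\subsection{Monotonicity and censoring}

If $A\subset B$ are ideals of $\Z^d$, the chain in $B\setminus A$ can be viewed as a chain on the ideals between the \textit{floor} $A$ and the \textit{ceiling} $B$. For the box we take $A=\Z^d\setminus\N^d$ and $B=A\cup\La$.

\begin{lemma}\label{lem-mono}
Run two chains with the same clocks and the same attempts. If the floor, the ceiling and the initial state of the first are contained in those of the second, then the first is contained in the second at all times.
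\end{lemma}

\begin{proof}
A cube added to the smaller ideal is either present in the larger one or is added to it. A cube removed from the larger ideal is either absent from the smaller one or is removed from it.
\end{proof}

In particular, all initial states have coalesced once $X_t$ has visited $\varnothing$. Hence
\begin{equation}\label{eq-hit}
\Delta(t)\le\PP(X_s\ne\varnothing\text{ for all }s\le t).
\end{equation}

The next lemma is the censoring inequality of \cite{PW}. We recall its short proof, since our state space has hard constraints.

\begin{lemma}\label{lem-censor}
Let $\widetilde X_t$ be obtained from $X_t$ by switching clocks off according to a schedule that is independent of the clocks and the attempts. Then $\EE f(X_t)\le\EE f(\widetilde X_t)$ for every increasing $f$.
\end{lemma}

\begin{proof}
A ring at $x$ acts on functions by the conditional expectation $H_x$ given the other cubes. This operator is self-adjoint in $L^2(\pi_\La)$, and it preserves increasing functions by Lemma \ref{lem-mono}. Two increasing functions on a two-point chain are positively correlated, so $\langle g,H_xf\rangle\le\langle g,f\rangle$ for increasing $f$ and $g$.

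Given the rings and the schedule, the expectation of $f$ is $\langle h,H_{x_1}\cdots H_{x_n}f\rangle$, where $h$ is the density of the initial state. Since $h$ is increasing, deleting a factor can only increase this expression.
\end{proof}

\subsection{Erosion at linear speed}

Put $\theta=a/d$, so that $a-\theta\ge\theta$. For a random ideal $X$ of $\La$ define
$$
N(X)=\max_{x\in\La}\ e^{\theta|x|}\,\PP(x\in X).
$$

Let $R\ge2$ be an integer and $s\in\{0,\dots,R-1\}^d$. We call $x$ a \textit{wall cube} if $x_i\equiv s_i\pmod R$ for some $i$. The other cubes fall into \textit{cells}, which are boxes of side $R-1$. A \textit{sweep} consists in choosing $s$ uniformly at random and running the chain for time $T$ with the clocks of the wall cubes switched off.

\begin{lemma}\label{lem-sweep}
One can choose $R$, $T$ and $C_1$, independently of $\La$, so that a sweep applied to any random ideal $X$ produces an ideal $X'$ with
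$$
N(X')\le\tfrac12N(X)+C_1 .
$$
\end{lemma}

\begin{proof}
\emph{Step} 1. Fix $s$ and a cell $D$. Call a cube $y\in D\cap\La$ \textit{held} if it lies below a wall cube of $X$. Call it \textit{barred} if it lies above a wall cube of $\La\setminus X$. Note that $y$ is held if and only if, for some $l$, the nearest wall cube above $y$ in the direction $e_l$ belongs to $X$.

The remaining cubes of $D\cap\La$ form a region $\La_D$. During the sweep held cubes stay occupied, barred cubes stay vacant, and the cubes of $\La_D$ evolve as the chain in that region. Up to translation there are finitely many possible regions $\La_D$. So we can choose $T=T(R)$ such that each of these chains is within total variation distance $e^{-aR}$ of equilibrium at time $T$.

\emph{Step} 2. Fix $x\in D\cap\La$, and let $\rho$ be its distance to the set of wall cubes. Choose $i$ with $x_i\ge|x|/d$ and put $x(j)=x-je_i$. Let $\sigma$ be the least $j>0$ for which $x(j)$ is a wall cube; then $\rho\le\sigma<R$.

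Suppose $x\in\La_D$, and let $j\ge1$ be the least integer with $x(j)\notin\La_D$. Applying \eqref{eq-F2} in $\La_D$ with $y=x(j-1)$, we get
$$
\PP(x\in X'\mid X)\le C_0e^{-aj}+e^{-aR}.
$$
Since $x$ is not barred, there are three possibilities:
\begin{itemize}
\item $j<\sigma$ and $x(j)$ is held;
\item $j=\sigma$ and $x(\sigma)\in X$;
\item $j=x_i+1$, so that $x(j)$ is outside $\La$.
\end{itemize}
For the same reason, either $x(\sigma)\in X$ or $x_i<\sigma$. The error term $e^{-aR}$ is at most $e^{-a\sigma}$ in the first case and at most $e^{-ax_i}$ in the second.

If $x\notin\La_D$, then $x\in X'$ only when $x=x(0)$ is held. Altogether,
\begin{equation}\label{eq-sweep}
\PP(x\in X')\le C_0\sum_{0\le j<\sigma}e^{-aj}\,\PP\bigl(x(j)\text{ is held}\bigr)
+2C_0e^{-a\sigma}\,\PP\bigl(x(\sigma)\in X\bigr)+2C_0e^{-ax_i}.
\end{equation}

\emph{Step} 3. For $j<\sigma$, each of the $d$ nearest wall cubes above $x(j)$ has coordinate sum at least $|x|-j+\rho$. Hence
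$$
\PP\bigl(x(j)\text{ is held}\bigr)\le d\,N(X)\,e^{-\theta(|x|-j+\rho)},\qquad
\PP\bigl(x(\sigma)\in X\bigr)\le N(X)\,e^{-\theta(|x|-\sigma)}.
$$
We substitute these bounds into \eqref{eq-sweep} and use $a-\theta\ge\theta$, $\sigma\ge\rho$ and $ax_i\ge\theta|x|$. The result is
$$
e^{\theta|x|}\,\PP(x\in X')\le C_1e^{-\theta\rho}N(X)+C_1,
$$
where $C_1\ge1$ does not depend on $R$. This inequality also holds for a wall cube $x$, since then $\rho=0$ and $x$ does not change.

Finally we average over $s$. The mean of $e^{-\theta\rho}$ is at most $2d/\bigl((1-e^{-\theta})R\bigr)$, which is less than $1/(2C_1)$ for large $R$.
\end{proof}

Let $P_k$ denote the pile $\{x\in\N^d:|x|<k\}$.

\begin{proposition}\label{prop-erosion}
There is a constant $C_2$ with the following properties, for all $t\ge0$ and all integers $k,r\ge1$.

{\rm(i)} $\PP(X_{t+C_2k}\not\subset P_r)\le\PP(X_t\not\subset P_k)+C_2(r+1)^{d-1}e^{-\theta r}$.

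{\rm(ii)} For every $\eta>0$ there is $S(\eta)$, independent of $\La$, $t$ and $k$, such that
$$
\Delta\bigl(t+C_2k+S(\eta)\bigr)\le\PP(X_t\not\subset P_k)+\eta .
$$
\end{proposition}

\begin{proof}
(i) Leave the chain unchanged up to time $t$. Then perform $\lceil\theta k/\log2\rceil$ independent sweeps, and keep all clocks off for the remaining time. For large $C_2$ the sweeps fit into the time $C_2k$.

Conditionally on $X_t\subset P_k$ we have $N(X_t)\le e^{\theta k}$. By Lemma \ref{lem-sweep}, the conditional value of $N$ after the sweeps is at most $1+2C_1$. An ideal not contained in $P_r$ contains one of the at most $(r+1)^{d-1}$ cubes of $\N^d$ with $|x|=r$. This proves (i) for the censored chain, and Lemma \ref{lem-censor} transfers it to $X$.

(ii) Choose $r$ so that the last term in (i) is at most $\eta/2$. Consider the chain on all piles at $0$, with no ceiling, started from $P_r$. It does not explode, because a pile of $n$ cubes has at most $dn+1$ addable cubes. It is irreducible and has a finite reversible measure, by \eqref{eq-tail}. So it is recurrent, and there is $S(\eta)$ such that it visits $\varnothing$ by time $S(\eta)$ with probability at least $1-\eta/2$.

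By Lemma \ref{lem-mono}, this chain dominates the chain in $\La$ started from any ideal contained in $P_r$. Now apply (i) and \eqref{eq-hit}.
\end{proof}

\subsection{Concentration of the extreme cubes}

An ideal $I$ of $\La$ is determined by the lengths of its columns in the direction $e_i$. Let $\dist_i(I,I')$ be the largest difference between the lengths of corresponding columns of $I$ and $I'$. Let $\ell_i(I)$ be the length of the column on the $i$th coordinate axis. This is the longest column, so
\begin{equation}\label{eq-hull}
I\subset\prod_{i=1}^d\,[0,\ell_i(I)).
\end{equation}

\begin{lemma}\label{lem-var}
For $L\ge2$ and $t\ge0$ one has $\Var\ell_i(X_t)\le C(t+1)\log^2L$.
\end{lemma}

\begin{proof}
Let $g_t(I)$ be the mean of $\ell_i$ at time $t$ for the chain started from $I$. We claim that
\begin{equation}\label{eq-lip}
|g_t(I')-g_t(I)|\le\dist_i(I,I').
\end{equation}
Put $k=\dist_i(I,I')$. With the floor $A$ and the ceiling $B$ as above, we have
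$$
A\subset A+ke_i,\qquad B\subset B+ke_i,\qquad A\cup I'\subset(A\cup I)+ke_i .
$$
By Lemma \ref{lem-mono}, the chain started from $I'$ is dominated by the translate by $ke_i$ of a copy of the chain started from $I$. Looking at the $i$th axis, we get $g_t(I')\le g_t(I)+k$. By symmetry \eqref{eq-lip} follows.

The length of a given column changes by steps $\pm1$, at total rate at most $1$. There are at most $L^{d-1}$ columns. Hence, for $u\le v\le u+1$,
$$
\PP\bigl(\dist_i(X_u,X_v)\ge k\mid X_u\bigr)\le L^{d-1}/k!,
\qquad\text{so}\qquad
\EE\bigl[\dist_i(X_u,X_v)^2\mid X_u\bigr]\le C\log^2L .
$$
The process $u\mapsto g_{t-u}(X_u)$ is a martingale that ends at $\ell_i(X_t)$. By \eqref{eq-lip}, the conditional variance of its increment over $[u,v]$ is
$$
\Var\bigl(g_{t-v}(X_v)\mid X_u\bigr)\le\EE\bigl[(g_{t-v}(X_v)-g_{t-v}(X_u))^2\mid X_u\bigr]\le C\log^2L .
$$
It remains to split $[0,t]$ into at most $t+1$ such intervals.
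\end{proof}

\subsection{Proof of Theorem \ref{thm-cutoff}}

\begin{proof}
\emph{Step} 1. The function $m(t)=\max_i\EE\,\ell_i(X_t)$ is continuous, and $m(0)=L$. Since columns change at rate at most $1$, we have $m(t)\ge L-t$.

Apply Proposition \ref{prop-erosion}(i) with $t=0$ and $k=dL$, so that $X_0\subset P_k$. If $\ell_i(I)>r$, then $I\not\subset P_r$. Summing over $r$, we see that $m(C_2dL)$ is bounded by a constant.

Put $w=K\sqrt L\log L$, where $K=K(\eps)$ is chosen below. For large $L$ there is therefore a time $t_*$ with
$$
m(t_*)=w,\qquad L-w\le t_*\le C_2dL .
$$
By Lemma \ref{lem-var}, $\Var\ell_i(X_{t_*})\le C_3L\log^2L$ for all $i$. Choose $K$ so that $(d+4)C_3/K^2\le\eps/2$.

\emph{Step} 2. For some $i$ we have $\EE\,\ell_i(X_{t_*})=w$. By Chebyshev's inequality, $\ell_i(X_{t_*})\ge w/2$ with probability at least $1-\eps/2$. By \eqref{eq-F1} with $y=0$, the same event has $\pi_\La$-probability at most $C_0e^{-aw/2}$. Hence $\Delta(t_*)>1-\eps$ for large $L$, and
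$$
\tmix(1-\eps)\ge t_* .
$$

\emph{Step} 3. Again by Chebyshev's inequality, with probability at least $1-\eps/2$ we have $\ell_i(X_{t_*})\le2w$ for all $i$. In that case \eqref{eq-hull} gives $X_{t_*}\subset P_k$ with $k=\lceil2dw\rceil$. By Proposition \ref{prop-erosion}(ii),
$$
\tmix(\eps)\le t_*+C_2\lceil2dw\rceil+S(\eps/2).
$$
The three steps together give all the inequalities of the theorem.
\end{proof}

\section{A phase transition in high dimension}\label{sect5}

The estimate of Lemma \ref{lem-freeze} keeps the surface close to its floor in every dimension. A floor with many corners, however, leaves room for a phase transition in the thin layer above it. Let $q_m\in(0,1)$ be the root of the equation
$$
q(1+q)^m=1 .
$$
Then $1/q_m\sim m/\log m$ as $m\to\infty$.

\begin{theorem}\label{thm-ising}
Let $m$ be large enough and let $q=q_m$.

{\rm(i)} For $d\ge2m+3$ there is a frozen ideal $J\subset\Z^d$ such that $\G(J)$ contains more than one measure.

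{\rm(ii)} For $d\ge4m$ and large $n$ there are regions in $\Z^d$ of diameter $O(n)$ for which $\tmix(1/4)\ge\exp(cn^{m-1})$, where $c>0$ does not depend on $n$.
\end{theorem}

We use two known facts about the nearest-neighbor Ising model on $\Z^m$, $m\ge3$, in zero field.
\begin{itemize}
\item The critical inverse temperature satisfies $\beta_c\le G_m/(2m)$, where $G_m$ is the expected number of visits of the simple random walk to its starting point (Fr\"ohlich--Simon--Spencer \cite{FSS}). Here $G_m\to1$ as $m\to\infty$.
\item For $\beta>\beta_c$, the probability of zero magnetization on a torus of large side $n$ is at most $\exp(-cn^{m-1})$ (Pisztora \cite{Pis}, Bodineau \cite{Bod}; for the torus see Gheissari--Sinclair \cite{GS}).
\end{itemize}

\begin{proof}
\emph{Step} 1. Define a map $\frac12\Z\to\Z^2$ by $j\mapsto(j,-j)$ and $j+\frac12\mapsto(j+1,-j)$ for $j\in\Z$. Let $\Gamma$ be a subgraph of the grid $\Z^k$. Apply the map coordinatewise to the vertices of $\Gamma$ and to the midpoints of its edges, and call the image $\La(\Gamma)\subset\Z^{2k}$. By appending zero coordinates we may also place it in any higher dimension.

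Vertices go to cubes with $|x|=0$ and edges to cubes with $|x|=1$, so $\La(\Gamma)$ is convex. A vertex lies below an edge exactly when it is an endpoint of that edge. Thus an ideal of $\La(\Gamma)$ consists of a set $W$ of vertices and an arbitrary set of edges with both ends in $W$.

Suppose $\Gamma$ is finite and $2m$-regular, and let $b(W)$ be the number of edges leaving $W$. There are $m\#W-b(W)/2$ edges inside $W$. Summing over their subsets, we find that $W$ has the weight
$$
q^{\#W}(1+q)^{m\#W-b(W)/2}=(1+q)^{-b(W)/2}.
$$
This is the Ising model in zero field at the inverse temperature
$$
\beta=\tfrac14\log(1+q_m)=\frac{\log(1/q_m)}{4m}.
$$
For large $m$ we have $\beta>G_m/(2m)\ge\beta_c$.

\emph{Step} 2. The torus $(\Z/4n\Z)^m$ is a product of $m$ perimeters of squares, so it is isomorphic to a subgraph $\Gamma$ of $\Z^{2m}$. Consider the chain in the region $\La(\Gamma)\subset\Z^{4m}$. One move changes $\#W$ by at most $1$. So the ideals with positive magnetization are separated from those with negative magnetization by a set of measure at most $\exp(-cn^{m-1})$, and the two parts have equal measure. The total jump rate is $O(n^m)$. The bottleneck bound \cite[Chapter 7]{LP} now gives (ii).

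\emph{Step} 3. Let $\La=\La(\Z^m)\subset\Z^{d-3}$. Sample $W$ from the plus phase or from the minus phase of the Ising model, and include each edge inside $W$ independently with probability $q/(1+q)$. The computation of Step 1, carried out in finite sets, shows that we obtain two distinct measures on the ideals of $\La$ with the Gibbs property for the weight $q^{\text{volume}}$.

To turn them into measures on ideals of $\Z^d$, we use the frozen ideal
$$
J_*=\bigcup_{i\bmod3}\{z\in\Z^3:\ z_i<0,\ z_{i-1}\le0\}.
$$
The cube $0$ is a corner of $J_*$. Every other $z\notin J_*$ has an index $i$ with $z_{i-1}\ge1$ and $z_{i+1}\ge0$, and then the whole ray $z-\N e_i$ avoids $J_*$.

Let $\La^\uparrow$ be the set of cubes of $\Z^{d-3}$ lying weakly above some cube of $\La$, and put
$$
J=\bigl((\Z^{d-3}\setminus\La^\uparrow)\times\Z^3\bigr)\cup(\La\times J_*).
$$
This is a frozen ideal. For every ideal $I$ of $\La$, the set $J\cup(I\times\{0\})$ is an ideal with core $J$. A finite change of such an ideal cannot remove a cube of $J$. Nor can it add a cube outside $\La\times\{0\}$, since every vacant cube outside $\La\times\{0\}$ lies above an infinite vacant ray. Therefore the map $I\mapsto J\cup(I\times\{0\})$ carries our two measures to two distinct elements of $\G(J)$. This proves (i).
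\end{proof}

\begin{remark}
Taking $m=\lfloor d/4\rfloor$, we see that in general regions mixing can be exponentially slow even when the bias $1/q$ is of order $d/\log d$. In boxes, by Theorem \ref{thm-cutoff}, any bias suffices. We do not know the least $d$ for which some set $\G(J)$ has more than one element.
\end{remark}

\begin{thebibliography}{99}

\bibitem{AT} A.~Aggarwal and F.~Toninelli, Mixing times for Glauber dynamics of lozenge tilings of the hexagon, arXiv:2605.26664.

\bibitem{BBHM} I.~Benjamini, N.~Berger, C.~Hoffman and E.~Mossel, Mixing times of the biased card shuffling and the asymmetric exclusion process, Trans. Amer. Math. Soc. 357 (2005).

\bibitem{BPA} D.~P.~Bhatia, M.~A.~Prasad and D.~Arora, Asymptotic results for the number of multidimensional partitions of an integer and directed compact lattice animals, J. Phys. A 30 (1997).

\bibitem{Bod} T.~Bodineau, Slab percolation for the Ising model, Probab. Theory Related Fields 132 (2005).

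\bibitem{BLP} J.~Bricmont, J.~L.~Lebowitz and C.-E.~Pfister, On the equivalence of boundary conditions, J. Stat. Phys. 21 (1979).

\bibitem{BN} A.~Bufetov and P.~Nejjar, Cutoff profile of ASEP on a segment, Probab. Theory Related Fields 183 (2022).

\bibitem{CMT} P.~Caputo, F.~Martinelli and F.~L.~Toninelli, Convergence to equilibrium of biased plane partitions, Random Structures Algorithms 39 (2011).

\bibitem{Cha} S.~Chatterjee, Superconcentration in surface growth, Random Structures Algorithms 62 (2023).

\bibitem{CG} C.~Cuenca and V.~Gorin, $q$-deformed character theory for infinite-dimensional symplectic and orthogonal groups, Selecta Math. 26 (2020); arXiv:1812.06523.

\bibitem{FSS} J.~Fr\"ohlich, B.~Simon and T.~Spencer, Infrared bounds, phase transitions and continuous symmetry breaking, Comm. Math. Phys. 50 (1976).

\bibitem{Geo} H.-O.~Georgii, Gibbs measures and phase transitions, 2nd ed., de Gruyter, 2011.

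\bibitem{GS} R.~Gheissari and A.~Sinclair, Low-temperature Ising dynamics with random initializations, Ann. Appl. Probab. 33 (2023).

\bibitem{Gor} V.~Gorin, The $q$-Gelfand--Tsetlin graph, Gibbs measures and $q$-Toeplitz matrices, Adv. Math. 229 (2012); arXiv:1011.1769.

\bibitem{GO} V.~Gorin and G.~Olshanski, A quantization of the harmonic analysis on the infinite-dimensional unitary group, J. Funct. Anal. 270 (2016); arXiv:1504.06832.

\bibitem{GPR} S.~Greenberg, A.~Pascoe and D.~Randall, Sampling biased lattice configurations using exponential metrics, Proc. 20th ACM--SIAM Symposium on Discrete Algorithms, 2009.

\bibitem{GRS} S.~Greenberg, D.~Randall and A.~P.~Streib, Sampling biased monotonic surfaces using exponential metrics, Combin. Probab. Comput. 29 (2020).

\bibitem{LL} C.~Labb\'e and H.~Lacoin, Cutoff phenomenon for the asymmetric simple exclusion process and the biased card shuffling, Ann. Probab. 47 (2019).

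\bibitem{LP} D.~A.~Levin and Y.~Peres, Markov chains and mixing times, 2nd ed., Amer. Math. Soc., 2017.

\bibitem{Lig} T.~M.~Liggett, Coupling the simple exclusion process, Ann. Probab. 4 (1976).

\bibitem{OR} A.~Okounkov and N.~Reshetikhin, Random skew plane partitions and the Pearcey process, Comm. Math. Phys. 269 (2007).

\bibitem{ORV} A.~Okounkov, N.~Reshetikhin and C.~Vafa, Quantum Calabi--Yau and classical crystals, in: The unity of mathematics, Birkh\"auser, 2006.

\bibitem{Ols} G.~Olshanski, Macdonald polynomials and extended Gelfand--Tsetlin graph, Selecta Math. 27 (2021); arXiv:2007.06261.

\bibitem{PW} Y.~Peres and P.~Winkler, Can extra updates delay mixing?, Comm. Math. Phys. 323 (2013).

\bibitem{Pet} L.~Petrov, Noncolliding Macdonald walks with an absorbing wall, SIGMA 18 (2022); arXiv:2204.09206.

\bibitem{Pis} A.~Pisztora, Surface order large deviations for Ising, Potts and percolation models, Probab. Theory Related Fields 104 (1996).

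\bibitem{She} S.~Sheffield, Random surfaces, Ast\'erisque 304 (2005).

\end{thebibliography}

\end{document}
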